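\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{Rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cd}{\mathcal{D}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\cn}{\mathcal{N}}
\newcommand{\vr}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{\bf Discrete energy levels and convergence to equilibrium for a nonlinear Choquard equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe the set of all finite energy solutions of
$$
-\Delta u+V(x)u=\Big(\frac1{|x|^\mu}\ast|u|^2\Big)u\quad\mbox{in}\quad\R^N,\qquad 0<\mu<\min\{N,4\},
$$
with no condition on their sign or symmetry. If $V$ is a positive constant, their energies form a sequence tending to infinity, and each level consists of finitely many connected families, compact up to translations. In particular, the Schr\"odinger--Newton equation has discrete spectrum. If $V$ is periodic up to an attractive term vanishing at infinity, the energies form an unbounded well-ordered set. For $\mu<2$, every global solution of the associated heat or damped Klein--Gordon equation converges to a single stationary state. The main tool is a one-sided \L ojasiewicz inequality, valid at every energy level although the Palais--Smale condition fails.
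\end{abstract}

\section{Introduction and main results}

This paper is concerned with the whole set of solutions of the nonlinear Choquard equation
$$
\left\{\aligned&-\Delta u+V(x)u=\Big(\frac1{|x|^\mu}\ast|u|^2\Big)u\quad\mbox{in}\quad\R^N,\\
&u\in H^1(\R^N,\C),\endaligned\right.\eqno{(P)}
$$
where $N\geq1$, $0<\mu<\min\{N,4\}$ and $V$ is a positive continuous function.

If $u$ solves $(P)$ and $\omega\in\R$, then $\Psi=e^{i\omega t}u$ is a standing wave of the Hartree equation
$$
i\partial_t\Psi=-\Delta\Psi+(V(x)-\omega)\Psi-\big(|x|^{-\mu}\ast|\Psi|^2\big)\Psi .
$$
The best known case is $N=3$, $\mu=1$. It appears in Pekar's theory of the polaron and in Choquard's model of a one-component plasma. It is also called the Schr\"odinger--Newton equation, and Penrose \cite{Pe} proposed its solutions as the stationary states of a self-gravitating quantum particle. The solutions of $(P)$ are the critical points of the energy
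$$
I(u)=\frac12\int_{\R^N}\big(|\nabla u|^2+V|u|^2\big)-\frac14\int_{\R^N}\Big(\frac1{|x|^\mu}\ast|u|^2\Big)|u|^2 .
$$

For constant $V$, the positive solutions are well understood. Lieb \cite{Li} proved that the ground state of the Schr\"odinger--Newton equation exists and is unique. For symmetry, uniqueness and nondegeneracy with general Riesz kernels, see the recent works \cite{FLZ,XZZ}. There are many other solutions: infinitely many radial ones \cite{L80,TM}, odd ones \cite{GV}, and solutions with other prescribed symmetries, see the survey \cite{Guide} and the computations in \cite{HMT}. These results concern particular families. To our knowledge, it has remained open whether the energies of \emph{all} solutions form a discrete set, and whether solutions of bounded energy can split into pieces far from each other.

For nonconstant $V$, the main obstacle is the failure of the Palais--Smale condition. For periodic $V$, Ackermann obtained infinitely many geometrically distinct solutions \cite{A1} and, under an isolatedness assumption, multibump solutions \cite{A2}. Potentials tending to zero were treated in the semiclassical regime in \cite{Se,MS3}. Outside that regime they were studied by Alves, Figueiredo and Yang \cite{AFY}, whose paper is our starting point. They restore compactness by penalizing the nonlinearity, and must then assume that $V$ is large enough outside a ball in order to return to the original equation.

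We show that, for a wide class of potentials, the unmodified functional has a property that replaces the Palais--Smale condition and gives information on every solution. We assume that
$$
V=V_\infty+W,\quad \inf V>0,\quad V_\infty \mbox{ is $\Z^N$-periodic},\quad W(x)\to0\ \mbox{ as }|x|\to\infty,\eqno{(V_1)}
$$
with $V_\infty$ and $W$ continuous. The part vanishing at infinity is required to be absent or attractive. That is, there are $C_0,R_0>0$ and a positive nonincreasing function $w$ with $w(r)\leq C_0w(2r)$ such that
$$
W\equiv0\qquad\mbox{or}\qquad w(|x|)\leq-W(x)\leq C_0w(|x|)\ \mbox{ for }|x|\geq R_0.\eqno{(V_2)}
$$

Our first result concerns constant potentials.

\begin{thm}\label{T1}
Assume that $0<\mu<\min\{N,4\}$ and $V\equiv1$.
\begin{itemize}
\item[$(1)$] The energies of the nontrivial solutions of $(P)$ form a sequence $0<c_1<c_2<\cdots$ with $c_k\to\infty$.
\item[$(2)$] The set of solutions with energy $c_k$ is compact in $H^1$ up to translations and has finitely many connected components.
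\item[$(3)$] If $\mu<2$, then for each integer $\ell$ only finitely many of these levels contain a solution of Morse index at most $\ell$.
\end{itemize}
\end{thm}

\noindent{\bf Example 1:} Consider the Schr\"odinger--Newton eigenvalue problem
$$
-\Delta u-\big(|x|^{-1}\ast|u|^2\big)u=\lambda u,\qquad u\in H^1(\R^3,\C),\qquad\int_{\R^3}|u|^2=1 .
$$
By scaling and the Poho\v zaev identity, its eigenvalues are exactly the numbers $\lambda_k=-(3c_k)^{-2}$. Thus the full spectrum, including nonradial and rotating states, accumulates only at $0$.

\medskip

For general potentials we have the following result.

\begin{thm}\label{T2}
Assume that $0<\mu<\min\{N,4\}$ and that $(V_1)$--$(V_2)$ hold.
\begin{itemize}
\item[$(1)$] Problem $(P)$ has real solutions of arbitrarily large energy.
\item[$(2)$] The set of critical values of $I$ is well-ordered. That is, every nonempty family of solutions has a member of least energy.
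\item[$(3)$] The set of solutions with a given energy is compact if $W\not\equiv0$, and compact up to $\Z^N$-translations if $W\equiv0$.
\end{itemize}
\end{thm}

\noindent{\bf Example 2:} Neither symmetry, nor monotonicity, nor a minimal rate of decay is needed. The theorem applies to
$$
V(x)=2+\cos(2\pi x_1)-\frac{2+\sin(x_1^3)}{4\log(e+|x|)}+\varphi(x),
$$
where $\varphi\geq0$ is any continuous function with compact support.

\medskip

Discreteness should not be expected in Theorem \ref{T2}, because a periodic potential can hold several bumps at arbitrarily large distances \cite{A2}.

The same method determines the long time behavior of the dissipative equation
\begin{equation}\label{flow}
\tau u_{tt}+u_t-\Delta u+V(x)u=\Big(\frac1{|x|^\mu}\ast|u|^2\Big)u,\qquad\tau\geq0 .
\end{equation}
We consider the usual energy solutions: $u$ is continuous in $H^1$, and $u_t$ is continuous in $L^2$ if $\tau>0$, or locally square integrable in $L^2$ if $\tau=0$.

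\begin{thm}\label{T3}
Assume that $0<\mu<\min\{N,2\}$ and that $(V_1)$--$(V_2)$ hold. If $u$ solves \eqref{flow} for all $t\geq0$, then there is a solution $u_\infty$ of $(P)$, possibly zero, such that
$$
u(t)\to u_\infty\ \mbox{ in }H^1\quad\mbox{and}\quad\tau u_t(t)\to0\ \mbox{ in }L^2\quad\mbox{as }t\to\infty .
$$
\end{thm}

This is a soliton resolution for arbitrary data, in which at most one soliton survives. For local nonlinearities, convergence is known for nonnegative solutions of the heat equation \cite{BJP} and for radial solutions of the damped Klein--Gordon equation \cite{BRS}. For the latter equation it is false in general, since two solitons of opposite signs can move apart forever \cite{CMYZ}.

The proofs rest on Theorem \ref{GI}. For every $c\in\R$, it provides $\theta,\vr,C>0$ such that
\begin{equation}\label{key}
(I(u)-c)^{1-\theta}\leq C\|I'(u)\|\qquad\mbox{whenever}\quad c\leq I(u)\leq c+\vr .
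\end{equation}
In contrast with Simon's inequality \cite{Si}, $u$ need not be close to a critical point. The reason is the following. If $u$ splits into pieces at distance $d$, their interaction lowers the energy by at least a multiple of $d^{-\mu}$, whatever their signs. It changes the gradient by $O(d^{-\mu})$, and Simon's inequality for each piece raises this error to a power larger than one. The gain therefore absorbs the error.

The idea of combining Simon's inequality with an interaction of favorable sign comes from Brendle's work on the Yamabe flow \cite{Br}, where the bubbles are positive and explicit. That the Riesz attraction dominates exponentially small interactions was used in \cite{GV} to construct odd solutions. We also use a local Poho\v zaev identity in the spirit of \cite{CDS}, Levine's concavity argument \cite{Le}, and the Lyapunov function of Haraux and Jendoubi \cite{HJ}.

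We need $I$ to be analytic and $\inf V>0$. Hence the general nonlinearities and the zero mass case of \cite{AFY} are not covered. The sign in $(V_2)$ cannot be reversed in \eqref{key}, see Remark \ref{sharp}.

Section 2 proves \eqref{key} and a minimax principle. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections 3, 4 and 5.

\vspace{0.4cm}

{\bf Notations}

\medskip

\noindent$\bullet$ $C$ and $\kappa$ are positive constants that may change from line to line. $B_r(x)$ is the open ball of radius $r$ about $x$, and $|\cdot|_s$ is the norm of $L^s(\R^N)$.

\noindent$\bullet$ We identify $\C$ with $\R^2$. The real Hilbert space $E=H^1(\R^N,\C)$ has the inner product $\langle u,v\rangle=\int(\nabla u\cdot\nabla v+Vu\cdot v)$. Its norm and the dual norm are both written $\|\cdot\|$. We put $\nu=\inf V$.

\noindent$\bullet$ $K(u)=|x|^{-\mu}\ast|u|^2$, \ $\cd(f,g)=\int(|x|^{-\mu}\ast f)g$, \ and \ $D(u)=\cd(|u|^2,|u|^2)$.

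\noindent$\bullet$ $q=4N/(2N-\mu)$. Then $q>2$, and $q$ is Sobolev subcritical because $\mu<4$.

\noindent$\bullet$ $I_\infty$ is the functional $I$ with $V_\infty$ in place of $V$. Note that $\inf V_\infty\geq\nu$. If $W\equiv0$, we set $w\equiv0$.

\noindent$\bullet$ $(u_n)$ is a $(PS)_c$ sequence if $I(u_n)\to c$ and $I'(u_n)\to0$.

\section{The gradient inequality}

Throughout this section, $0<\mu<\min\{N,4\}$ and $(V_1)$--$(V_2)$ hold. The Hardy--Littlewood--Sobolev inequality \cite[Theorem 4.3]{LL} gives
\begin{equation}\label{HLS}
|\cd(f,g)|\leq C|f|_{q/2}|g|_{q/2},\qquad\big||x|^{-\mu}\ast f\big|_{2N/\mu}\leq C|f|_{q/2}.
\end{equation}
So $I$ and $I_\infty$ are continuous polynomials on $E$. We recall the following classical result.

\begin{Prop}[\L ojasiewicz--Simon inequality \cite{Si,FM}]\label{LS}
Let $\Phi$ be real analytic on a Hilbert space. Suppose that $\Phi'(U)=0$ and that $\Phi''(U)$ is Fredholm. Then there are $\sigma\in(1,2]$ and $C>0$ such that
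$$
|\Phi(u)-\Phi(U)|\leq C\|\Phi'(u)\|^\sigma\quad\mbox{for all $u$ near $U$}.
$$
\end{Prop}

This applies to every critical point of $I$ and of $I_\infty$. Indeed,
\begin{equation}\label{Hess}
I''(U)[\phi,\phi]=\|\phi\|^2-\int K(U)|\phi|^2-2\cd(U\cdot\phi,U\cdot\phi),
\end{equation}
and the last two forms are compact, because $K(U)\in L^{2N/\mu}$, $U\in L^q$, and $E$ embeds compactly in $L^q_{loc}$.

We begin with the usual description of Palais--Smale sequences.

\begin{lem}\label{split}
Let $(u_n)$ be a $(PS)_c$ sequence. Up to a subsequence, there are $m\geq0$, points $y_n^1,\dots,y_n^m\in\Z^N$ whose mutual distances tend to infinity, and $U^1,\dots,U^m\in E\setminus\{0\}$ such that
$$
u_n-\sum_{i=1}^mU^i(\cdot-y_n^i)\to0\quad\mbox{in }E .
$$
For each $i$, either $y_n^i\equiv0$, and we put $I_i=I$, or $|y_n^i|\to\infty$, and we put $I_i=I_\infty$. Moreover, $I_i'(U^i)=0$ and $c=\sum_iI_i(U^i)$.
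\end{lem}

\begin{proof}
The sequence is bounded, since $4I(u)-I'(u)u=\|u\|^2$. Suppose that some profiles have been chosen, and put $z_n=u_n-\sum U^i(\cdot-y_n^i)$, so that $z_n(\cdot+y_n^i)\rightharpoonup0$. If $z_n\not\to0$ in $L^q$, Lions' lemma \cite{L84} gives $y_n\in\Z^N$ such that $z_n(\cdot+y_n)\rightharpoonup U\neq0$ along a subsequence. Then $|y_n-y_n^i|\to\infty$ and $u_n(\cdot+y_n)\rightharpoonup U$. We may assume that $y_n\equiv0$ or $|y_n|\to\infty$. Passing to the weak limit shows that $U$ is a critical point of $I$ or of $I_\infty$, respectively.

By \eqref{HLS}, nonzero critical points have norms bounded away from zero. Since $\sum\|U^i\|_{H^1}^2\leq\limsup\|u_n\|_{H^1}^2$, the process stops, with $z_n\to0$ in $L^q$. Then
$$
\|z_n\|^2=\langle u_n,z_n\rangle+o(1)=\int K(u_n)u_n\cdot z_n+o(1)\to0 .
$$
The formula for $c$ follows from \eqref{HLS} and the divergence of the mutual distances.
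\end{proof}

For $m\geq1$, let $\varrho_n(x)=\min_i|x-y_n^i|$. The functions $u_n$ need not decay exponentially, but they do after a correction of the size of the gradient.

\begin{lem}\label{decay}
Let $m\geq1$ and $\delta=\min\{1,\sqrt\nu/2\}$. For large $n$ there is $\tilde u_n\in E$ such that
$$
\|u_n-\tilde u_n\|\leq2\|I'(u_n)\|\qquad\mbox{and}\qquad\|e^{\delta\varrho_n}\tilde u_n\|\leq C .
$$
\end{lem}

\begin{proof}
By Lemma \ref{split} and \eqref{HLS}, $K(u_n)-\sum_iK(U^i)(\cdot-y_n^i)\to0$ in $L^{2N/\mu}$. Let $A_n=\{\varrho_n\leq R\}$. If $R$ is fixed large enough, then for large $n$ the form
$$
b_n(\phi,\psi)=\langle\phi,\psi\rangle-\int_{\R^N\setminus A_n}K(u_n)\,\phi\cdot\psi
$$
satisfies $b_n(\phi,\phi)\geq\frac12\|\phi\|^2$. Define the bounded sequence $(\tilde u_n)$ by
$$
b_n(\tilde u_n,\phi)=\int_{A_n}K(u_n)\,u_n\cdot\phi\qquad\forall\phi\in E .
$$
Then $b_n(u_n-\tilde u_n,\phi)=I'(u_n)\phi$, which gives the first estimate. Next, take $\phi=e^{2\psi}\tilde u_n$ with $\psi=\min\{\delta\varrho_n,T\}$. Since $|\nabla\psi|^2\leq\nu/4$,
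$$
\frac14\|e^\psi\tilde u_n\|^2\leq b_n(e^\psi\tilde u_n,e^\psi\tilde u_n)-\int|\nabla\psi|^2e^{2\psi}|\tilde u_n|^2=b_n(\tilde u_n,\phi)\leq Ce^{2\delta R}.
$$
Letting $T\to\infty$ gives the second estimate.
\end{proof}

We measure the loss of compactness by
$$
a_n=d_n^{-\mu}+\sum_{i:\,|y_n^i|\to\infty}w(|y_n^i|),\qquad d_n=\min_{i\neq j}|y_n^i-y_n^j|,
$$
with $d_n=\infty$ if $m\leq1$. Note that $a_n\to0$. The next lemma is the main estimate of the paper.

\begin{lem}\label{main}
Let $(u_n)$ be as in Lemma \ref{split}. There are $\sigma\in(1,2]$ and $\kappa,C>0$ such that, for large $n$,
$$
I(u_n)-c+\kappa a_n\leq C\|I'(u_n)\|^\sigma .
$$
\end{lem}

\begin{proof}
If $m=0$, apply Proposition \ref{LS} at $0$. Let $m\geq1$. We drop the index $n$ and put $g=\|I'(u)\|$. Since $I'$ is Lipschitz on bounded sets, Lemma \ref{decay} gives
\begin{equation}\label{tilde}
\|I'(\tilde u)\|\leq Cg,\qquad|I(u)-I(\tilde u)|\leq Cg^2 .
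\end{equation}

\emph{Step 1: decomposition.} Put
$$
\chi_i(x)=\frac{e^{-|x-y^i|}}{\sum_je^{-|x-y^j|}},\qquad u^i=\chi_i\tilde u,\qquad\mbox{so that}\quad\tilde u=\sum_iu^i .
$$
We have $|\nabla\chi_i|\leq2\chi_i\sum_{j\neq i}\chi_j$, and $\chi_i\leq e^{s(\varrho-|x-y^i|)}$ for $0\leq s\leq1$. Taking $s=\delta$ and $s=\delta/2$, respectively, we get
\begin{equation}\label{pieces}
\|e^{\delta|x-y^i|}u^i\|\leq C,\qquad|\nabla\chi_i|\leq Ce^{\delta\varrho}e^{-\delta d/2}.
\end{equation}
Lemma \ref{split} also gives
\begin{equation}\label{conv}
u^i(\cdot+y^i)\to U^i\quad\mbox{in }E .
\end{equation}
For $i\neq j$, it follows from \eqref{pieces} and $|x-y^i|+|x-y^j|\geq d$ that
\begin{equation}\label{cross}
|\langle u^i,u^j\rangle|+|u^i\cdot u^j|_{q/2}\leq Ce^{-\delta d}.
\end{equation}

\emph{Step 2: the energy.} By \eqref{HLS} and \eqref{cross},
$$
I(\tilde u)=\sum_iI(u^i)-\frac12\sum_{i<j}\cd(|u^i|^2,|u^j|^2)+O(e^{-\delta d}).
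$$
All terms of the second sum are nonnegative. By \eqref{conv}, a pair with $|y^i-y^j|=d$ contributes at least $\kappa d^{-\mu}$.

Suppose that $W\not\equiv0$ and $|y^i|\to\infty$. On $B_{|y^i|/2}(y^i)$, the function $-W$ lies between two positive multiples of $w(|y^i|)$. Outside this ball, the $L^2$ norm of $u^i$ is $O(e^{-\delta|y^i|/2})$. This is $o(w(|y^i|))$, since the doubling condition bounds $w$ from below by a power. Therefore
\begin{equation}\label{pot}
\int W|u^i|^2\leq-\kappa w(|y^i|),\qquad|Wu^i|_2\leq Cw(|y^i|).
\end{equation}
Altogether, for large $n$,
\begin{equation}\label{energy}
I(\tilde u)\leq\sum_iI_i(u^i)-\kappa a .
\end{equation}

\emph{Step 3: the gradient.} For $\phi\in E$ with $\|\phi\|\leq1$,
$$
I'(u^i)\phi=I'(\tilde u)(\chi_i\phi)+\int\nabla\chi_i\cdot(\tilde u\cdot\nabla\phi-\phi\cdot\nabla\tilde u)+\cd\big(|\tilde u|^2-|u^i|^2,\,u^i\cdot\phi\big).
$$
The first term is $O(g)$ and the second is $O(e^{-\delta d/2})$. By \eqref{cross}, the third equals $\sum_{j\neq i}\cd(|u^j|^2,u^i\cdot\phi)+O(e^{-\delta d})$. In this sum, restrict $u^i$ to $B_{d/4}(y^i)$ and $u^j$ to $B_{d/4}(y^j)$. By \eqref{HLS} and \eqref{pieces}, the error is $O(e^{-\delta d/4})$. Between these balls the kernel is at most $(d/2)^{-\mu}$. Hence $\|I'(u^i)\|\leq C(g+d^{-\mu})$, and \eqref{pot} yields
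\begin{equation}\label{grad}
\|I_i'(u^i)\|\leq C(g+a).
\end{equation}

\emph{Step 4: conclusion.} By \eqref{conv} and the $\Z^N$-invariance of $I_\infty$, we can apply Proposition \ref{LS} at each $U^i$. Let $\sigma>1$ be the smallest of the $m$ exponents. From \eqref{tilde}, \eqref{energy} and \eqref{grad},
$$
I(u)-c\leq\sum_i\big(I_i(u^i)-I_i(U^i)\big)-\kappa a+Cg^2\leq Cg^\sigma+Ca^\sigma-\kappa a .
$$
Since $a\to0$, we have $Ca^\sigma\leq\kappa a/2$ for large $n$.
\end{proof}

\begin{thm}\label{GI}
For every $c\in\R$ there are $\theta\in(0,\frac12]$ and $\vr,C>0$ such that \eqref{key} holds.
\end{thm}

\begin{proof}
Otherwise, for each $n\geq2$ there is $u_n$ such that $e_n=I(u_n)-c\in(0,1/n]$ and $n\|I'(u_n)\|\leq e_n^{1-1/n}$. This is a $(PS)_c$ sequence. Along a subsequence, Lemma \ref{main} gives
$$
e_n\leq Cn^{-\sigma}e_n^{\sigma(1-1/n)}\leq Cn^{-\sigma}e_n
$$
for large $n$, which is impossible.
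\end{proof}

We now use Theorem \ref{GI} in place of the Palais--Smale condition. Consider the real Nehari manifold
$$
\cn=\{u\in H^1(\R^N,\R)\setminus\{0\}:\ \|u\|^2=D(u)\}.
$$
It is smooth, closed and bounded away from $0$, and $I=\frac14\|u\|^2$ on it. Radial projection is an odd homeomorphism from $\cn$ onto the unit sphere. With $\gamma$ the Krasnoselskii genus, put
$$
\beta_k=\inf\Big\{\max_AI:\ A\subset\cn\mbox{ compact},\ A=-A,\ \gamma(A)\geq k\Big\}.
$$

\begin{lem}\label{minimax}
Every $\beta_k$ is the energy of a real solution of $(P)$, and $\beta_k\to\infty$.
\end{lem}

\begin{proof}
On $\cn$ we have $I'(u)u=0$, while the derivative of $\|u\|^2-D(u)$ in the direction $u$ is $-2\|u\|^2$. Hence $\|I'(u)\|\leq C\|\nabla_\cn I(u)\|$ on each sublevel of $\cn$. The flow $\dot u=-\nabla_\cn I(u)$ is odd and is defined for all $t\geq0$.

Suppose that no real solution has energy $c=\beta_k$, and take $\vr$ and $\theta$ from Theorem \ref{GI}. By \eqref{key}, no real solution has energy in $[c,c+\vr]$. If a trajectory stayed in $\{c<I\leq c+\vr\}$ for all $t\geq0$, then
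$$
-\frac d{dt}(I(u)-c)^\theta=\theta(I(u)-c)^{\theta-1}\|\dot u\|^2\geq\kappa\|\dot u\| .
$$
It would have finite length and converge to such a solution. So every trajectory starting in $\{I\leq c+\vr\}$ enters the open set $\{I<c\}$. On a compact set this happens within a uniform time. Applying this to an admissible set $A$ with $\max_AI\leq c+\vr$ contradicts the definition of $\beta_k$.

It remains to show that each sublevel $\cn\cap\{I\leq b\}$ has finite genus. On this set $\|u\|^2\leq4b$ and $|u|_q\geq\kappa$. By Lions' lemma, each such $u$ satisfies $\int_Qu^2\geq\kappa_b>0$ on some unit lattice cube $Q$. Divide all unit lattice cubes into cubes $Q_j$ of side $h$, and put $\alpha_j(u)=h^{-N/2}\int_{Q_j}u$. Then $\sum_j\alpha_j^2\leq4b/\nu$, and by Poincar\'e's inequality
$$
\kappa_b\leq\sum_{Q_j\subset Q}\alpha_j^2+Ch^2b .
$$
Fixing $h$ small, we find $\eta>0$, independent of $u$, with $\max_j|\alpha_j(u)|\geq2\eta$. Thus the numbers $s_j(u)=\operatorname{sign}(\alpha_j)(|\alpha_j|-\eta)_+$ do not all vanish, and at most $M=\lceil4b/(\nu\eta^2)\rceil$ of them are nonzero. Choose distinct $t_j\in(0,1)$. The map
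$$
u\mapsto\Big(\sum_js_j(u)\,t_j^{\,l}\Big)_{0\leq l<M}\in\R^M
$$
is odd and continuous. It has no zero, since Vandermonde matrices are invertible. So the genus is at most $M$.
\end{proof}

\begin{Rem}\label{sharp}
If $V_\infty\equiv1$, $W\geq0$, $W\not\equiv0$ and $W\to0$, then $\inf_\cn I$ equals the ground state energy of $I_\infty$ and is not attained. By the first part of the proof above, \eqref{key} must fail at this level.
\end{Rem}

\section{Proof of Theorem \ref{T1}}

In this section $V\equiv1$. Theorem \ref{GI} prevents critical values from accumulating from above. To exclude accumulation from below, we show that the forces between distant pieces cannot balance.

\begin{lem}\label{force}
Every sequence of solutions with bounded energy has a subsequence that converges in $E$ after translations.
\end{lem}

\begin{proof}
Apply Lemma \ref{split} and suppose that $m\geq2$. Since $I'(u_n)=0$, Lemma \ref{decay} gives
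\begin{equation}\label{exp}
\|e^{\delta\varrho_n}u_n\|\leq C .
\end{equation}
Passing to a subsequence and relabelling, we may assume that $|y_n^1-y_n^2|=d_n$. We may also assume that each $(y_n^j-y_n^1)/d_n$ either tends to infinity or converges to a point $z^j$. Let $J$ be the set of indices of the second kind. The points $z^j$, $j\in J$, are distinct, and there are at least two. Choose a unit vector $e$ and $i\in J$ such that
\begin{equation}\label{extreme}
e\cdot(z^i-z^j)>0\qquad\mbox{for all }j\in J\setminus\{i\}.
\end{equation}

Let $\zeta$ be smooth, equal to $1$ on $B_{d_n/4}(y_n^i)$, supported in $B_{d_n/2}(y_n^i)$, and such that $|\nabla\zeta|\leq C/d_n$. Write $u=u_n$ and $\rho=|u|^2$. Since $K(u)\in L^{2N/\mu}$ with $2N/\mu>N/2$, elliptic regularity gives $u\in L^\infty$. Hence $K(u)\in L^\infty$ and $u\in H^2$. We test the equation with $\zeta\,\partial_eu$, integrate by parts and symmetrize the nonlocal term. This yields
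\begin{multline}\label{poh}
\frac\mu4\iint\big(\zeta(x)-\zeta(y)\big)\frac{e\cdot(x-y)}{|x-y|^{\mu+2}}\,\rho(x)\rho(y)\\
=\int(\nabla\zeta\cdot\nabla u)\cdot\partial_eu-\frac12\int\partial_e\zeta\,\big(|\nabla u|^2+\rho-K(u)\rho\big).
\end{multline}
The kernel on the left is bounded by $Cd_n^{-1}|x-y|^{-\mu}$, so the computation is justified by first regularizing $|x|^{-\mu}$.

On the support of $\nabla\zeta$ we have $\varrho_n\geq d_n/4$. By \eqref{exp}, the right side of \eqref{poh} is $O(e^{-\delta d_n/4})$. On the left side we restrict $\rho$ to the balls $B_{\sqrt{d_n}}(y_n^j)$. By \eqref{HLS} and \eqref{exp}, the error is $O(e^{-\delta\sqrt{d_n}})$. Multiplying by $d_n^{\mu+1}$ and letting $n\to\infty$, we obtain
$$
|U^i|_2^2\sum_{j\in J\setminus\{i\}}|U^j|_2^2\,\frac{e\cdot(z^i-z^j)}{|z^i-z^j|^{\mu+2}}=0 .
$$
This contradicts \eqref{extreme}. Hence $m\leq1$.
\end{proof}

\begin{lem}\label{index}
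Assume that $\mu<2$. The solutions of Morse index at most $\ell$ have energy bounded by a constant depending only on $N$, $\mu$ and $\ell$.
\end{lem}

\begin{proof}
We may suppose that $\ell\geq1$ and $u\neq0$. Let $\rho=|u|^2$, and write $\rho(\Omega)=\int_\Omega\rho$. For a real Lipschitz function $\chi$ with compact support, the equation and \eqref{Hess} give
\begin{equation}\label{second}
I''(u)[\chi u,\chi u]=\int|\nabla\chi|^2\rho-2\cd(\chi\rho,\chi\rho).
\end{equation}
Let $A>0$ and $L\geq8$ be constants to be chosen. Define $r(x)>0$ by
$$
r(x)^{2-\mu}\rho\big(B_{r(x)}(x)\big)=A .
$$
Since $\mu<2$, this determines a continuous function, which tends to infinity with $|x|$. Moreover,
\begin{equation}\label{small}
\rho(B_s(x))\leq As^{\mu-2}\qquad\mbox{for }s\leq r(x).
\end{equation}
Put $S_1=\R^N$. As long as $S_j\neq\emptyset$, let $x_j$ minimize $r$ on $S_j$, and set
$$
r_j=r(x_j),\qquad S_{j+1}=\{x\in S_j:\ |x-x_j|\geq Lr(x)\}.
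$$
Then $r_i\leq r_j$ and $|x_i-x_j|\geq Lr_j$ for $i<j$.

We claim that $r\geq r_j/2$ on $B_{2r_j}(x_j)$. Indeed, a point $x$ of this ball with $r(x)<r_j/2$ would satisfy $|x-x_i|\geq(L-2)r_j\geq Lr(x)$ for all $i<j$. It would then lie in $S_j$, against the choice of $x_j$. By \eqref{small} and a covering,
$$
\rho(B_{2r_j}(x_j))\leq CAr_j^{\mu-2}.
$$

Take cut-off functions $0\leq\chi_j\leq1$, equal to $1$ on $B_{r_j}(x_j)$, supported in $B_{2r_j}(x_j)$, and with $|\nabla\chi_j|\leq2/r_j$. Put $\phi_j=r_j^{(4-\mu)/2}\chi_ju$. By \eqref{second},
$$
I''(u)[\phi_j,\phi_j]\leq CA-2^{1-\mu}A^2\leq-1,
$$
once $A=A(N,\mu)$ is fixed large enough. For $i<j$, the supports of $\phi_i$ and $\phi_j$ are at distance at least $Lr_j/2$, and so
$$
|I''(u)[\phi_i,\phi_j]|\leq C(r_ir_j)^{\mu/2}(Lr_j)^{-\mu}\leq CL^{-\mu}.
$$
Fix $L$ with $C\ell L^{-\mu}<1$. If $\ell+1$ points could be selected, $I''(u)$ would be negative definite on a space of dimension $\ell+1$. Hence the selection stops with a set $X$ of at most $\ell$ points, and
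$$
r(x)\geq\max\{r_1,\ \dist(x,X)/L\}\qquad\forall x\in\R^N .
$$

The set $\{\dist(\cdot,X)\leq Lr_1\}$ is covered by $C\ell L^N$ balls of radius $r_1$. For each integer $k\geq0$, the set $\{2^kLr_1<\dist(\cdot,X)\leq2^{k+1}Lr_1\}$ is covered by $C\ell L^N$ balls of radius $2^kr_1$ centered in it. Summing \eqref{small} over these balls gives
$$
|u|_2^2\leq C_\ell\,r_1^{\mu-2}.
$$
On the other hand, $I'(u)u=0$ and the Poho\v zaev identity
$$
(N-2)|\nabla u|_2^2+N|u|_2^2=\big(N-\tfrac\mu2\big)D(u)
$$
(see \cite[Proposition 3.1]{MS1}, whose proof also applies to complex $u$) give
$$
|u|_2^2=(4-\mu)I(u)=\frac{4-\mu}4D(u)\geq\kappa\,r_1^{-\mu}\rho(B_{r_1}(x_1))^2=\kappa A^2r_1^{\mu-4}.
$$
Comparing the two estimates bounds $r_1^{-1}$ in terms of $N$, $\mu$ and $\ell$. This bounds $|u|_2^2$, and hence $I(u)$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{T1}.}
By Proposition \ref{LS}, all solutions close to a given solution have the same energy. With Lemma \ref{force}, this shows that a bounded interval contains only finitely many critical values. Since the critical values are unbounded by Lemma \ref{minimax}, $(1)$ follows.

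The compactness in $(2)$ is Lemma \ref{force}. By Lyapunov--Schmidt reduction, the solution set is locally homeomorphic to a real analytic subset of a finite dimensional space. It is therefore locally connected, and its components are relatively open. Each component is invariant under translations. If one level contained infinitely many components, choosing a solution in each would contradict Lemma \ref{force}.

Finally, $(3)$ follows from $(1)$ and Lemma \ref{index}. $\Box$

\section{Proof of Theorem \ref{T2}}

Assertion $(1)$ is Lemma \ref{minimax}.

Critical values are nonnegative, since $I(u)=\frac14\|u\|^2$ for a solution. Let $c$ be the infimum of the energies of a nonempty family of solutions. By Theorem \ref{GI}, there is no critical value in $(c,c+\vr]$. Hence some member of the family has energy $c$, which proves $(2)$.

Now let $(u_n)$ be solutions with $I(u_n)=c$. Along a subsequence, Lemma \ref{main} gives $a_n=0$ for large $n$. Thus $m\leq1$ in Lemma \ref{split}, and $(u_n)$ converges after $\Z^N$-translations. If $W\not\equiv0$, then $w>0$, so $a_n=0$ also excludes a profile escaping to infinity. In that case $(u_n)$ itself converges, and $(3)$ is proved. $\Box$

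\section{Proof of Theorem \ref{T3}}

Since $\mu<\min\{N,2\}$, the fractional Hardy inequality and interpolation give
\begin{equation}\label{hardy}
|K(u)|_\infty\leq C|u|_2^{2-\mu}\|u\|^\mu .
\end{equation}
Hence $G(u)=K(u)u$ is a continuous cubic map from $E$ to $L^2$. In particular, solutions of \eqref{flow} satisfy the usual energy identities. Write $(\cdot,\cdot)$ for the real $L^2$ product, and put
$$
\ce=I(u)+\frac\tau2|u_t|_2^2,\qquad M=\frac12|u|_2^2 .
$$
Then
\begin{equation}\label{ids}
\ce'=-|u_t|_2^2,\qquad\tau M''+M'=3\tau|u_t|_2^2+\|u\|^2-4\ce .
\end{equation}
Terms with a factor $\tau$ are omitted when $\tau=0$.

\medskip

\emph{Step 1: $\ce(t)\geq0$ for all $t$.} Otherwise, after a shift in time, $\ce(0)<0$. Put $\Phi=\tau M+\int_0^tM$. By \eqref{ids},
$$
\Phi'-M(0)=\tau(u,u_t)+\int_0^t(u,u_t),\qquad\Phi''\geq3\tau|u_t|_2^2+4\int_0^t|u_t|_2^2-4\ce(0).
$$
So $\Phi'\to\infty$, and the Cauchy--Schwarz inequality gives $(\Phi'-M(0))^2\leq\frac23\Phi\Phi''$. For large $t$ we obtain $\Phi\Phi''\geq\frac54(\Phi')^2$. Then $\Phi^{-1/4}$ is positive, concave and strictly decreasing on a half-line, which is impossible.

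\medskip

\emph{Step 2: the solution is bounded.} By Step 1, $\int_0^\infty|u_t|_2^2\leq\ce(0)$, and so $M(t)\leq C(1+t)$. The function $h=M-2\ce(0)/\nu$ satisfies $\tau h''+h'\geq2\nu h$. Let $\lambda>0$ solve $\tau\lambda^2+\lambda=2\nu$, and put
$$
z=\tau h'+(1+\tau\lambda)h .
$$
Then $z'\geq\lambda z$. If $z$ were positive at some time, $\int_0^tz$ would grow exponentially, against the linear bound on $h$. Thus $z\leq0$, which gives $h\leq\max\{h(0),0\}$.

So $|u|_2$ is bounded, and \eqref{hardy} yields $D(u)\leq C\|u\|^\mu$. Since $\mu<2$ and $\ce\leq\ce(0)$, both $\|u\|$ and $\tau|u_t|_2^2$ are bounded.

\medskip

\emph{Step 3: the trajectory has finite length in $L^2$.} Let $\Lambda=-\Delta+V:E\to E^*$, and let $(\cdot,\cdot)_*$ be the inner product of $E^*$. Put
$$
\ch=\ce+\eta\tau\,(I'(u),u_t)_*,\qquad Z=|u_t|_2+\|I'(u)\| .
$$
If $\tau>0$, the equation and the symmetry of $G'(u)$ give
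$$
\ch'=-|u_t|_2^2+\eta\tau\Big(|u_t|_2^2-\big(u_t,G'(u)\Lambda^{-1}u_t\big)\Big)-\eta\|I'(u)\|^2-\eta(I'(u),u_t)_* .
$$
By Step 2, $G'(u):E\to L^2$ is uniformly bounded. Hence, for small $\eta>0$,
\begin{equation}\label{lyap}
\ch'\leq-\kappa Z^2 .
\end{equation}
This also holds if $\tau=0$, because then $I'(u)=-u_t$.

The function $\ch$ is bounded, so it decreases to a limit $c$, and $Z\in L^2(0,\infty)$. Along a sequence of times with $Z\to0$ we have $\ch-\ce\to0$. Therefore $\ce$ decreases to $c$ as well. In particular $I(u)\leq c+\vr$ for large $t$, with $\vr$ from Theorem \ref{GI}. For such $t$, since $\theta\leq\frac12$ and $\tau Z^2$ is bounded,
$$
(\ch-c)^{1-\theta}\leq(I(u)-c)_+^{1-\theta}+(C\tau Z^2)^{1-\theta}\leq CZ .
$$
If $\ch=c$ at some time, the solution is stationary from then on. Otherwise \eqref{lyap} gives $-\frac d{dt}(\ch-c)^\theta\geq\kappa Z$ for large $t$. In both cases $Z\in L^1(0,\infty)$.

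\medskip

\emph{Step 4: convergence.} By Steps 2 and 3, $u(t)$ converges to some $u_\infty$ strongly in $L^2$ and $L^q$, and weakly in $E$. By \eqref{HLS}, $G(u(t))\to G(u_\infty)$ in $E^*$ and $D(u(t))\to D(u_\infty)$. Choose $t_n\to\infty$ with $Z(t_n)\to0$. Then
$$
u(t_n)=\Lambda^{-1}\big(I'(u(t_n))+G(u(t_n))\big)\to u_\infty\quad\mbox{in }E .
$$
Thus $I'(u_\infty)=0$ and $I(u_\infty)=c$. Finally,
$$
\|u(t)\|^2+\tau|u_t(t)|_2^2=2\ce(t)+\frac12D(u(t))\to\|u_\infty\|^2 .
$$
Together with the weak convergence, this gives $u(t)\to u_\infty$ in $E$ and $\tau u_t(t)\to0$ in $L^2$. $\Box$

\end{document}
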